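\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[margin=2.2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,hyperref}

\allowdisplaybreaks
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Rer}{Re}
\DeclareMathOperator{\Imr}{Im}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\ol}{\overline}
\newcommand{\Ps}{\mathsf{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ve}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{conj}{Conjecture}
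\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{rmk}{Remark}

\numberwithin{equation}{section}

\title[Gaussian local limits of eigenfunctions]{Gaussian local limits of Laplacian eigenfunctions on almost every compact surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{58J51, 81Q50 (primary); 37A50, 42B20, 60G42, 60G60 (secondary)}
\keywords{Random wave conjecture, local weak limits, quantum unique ergodicity, Planck scale, fourth moment, generic metrics}

\begin{document}

\begin{abstract}
We describe the statistics of Laplacian eigenfunctions at the scale of the wavelength for almost every smooth metric on a compact surface. Every local weak limit of every sequence of eigenfunctions is a mixture of fields of one kind: a sum of countably many plane waves, plus an independent Gaussian field with continuous spectrum. The metric does not depend on the eigenvalue, and no exceptional subsequence is discarded.

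Consequently, for these metrics, Berry's random wave conjecture is equivalent to a quadratic statement, namely quantum unique ergodicity (QUE) in most balls at the Planck scale. We also obtain a fourth moment theorem. Along a sequence that is equidistributed in the phase space, the fourth moment is asymptotically at least $3$, and if it tends to $3$, then the eigenfunctions converge locally to the Gaussian random wave. The main tool is an inverse theorem valid for every metric: a non-Gaussian limit with continuous spectrum forces a correlation with a member of a short list of functions that depends only on the local geometry.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}
Let $(\M,g)$ be a compact connected smooth surface without boundary, with non-negative Laplacian $\Delta$ and normalized area $dm$. Denote by $E_\lambda$ the real span of the eigenfunctions of $\sqrt\Delta$ with eigenvalues in $[\lambda-1,\lambda+1]$. We call $\{u_j\}$ a \textit{high-frequency sequence} if
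\[u_j\in E_{\lambda_j},\quad\lambda_j\to\infty,\quad\text{and}\quad\int_\M u_j^2\,dm=1.\]
The main example is a sequence of real eigenfunctions, $\Delta u_j=\lambda_j^2u_j$. The sequence is \textit{equidistributed in the phase space} if its only semiclassical measure is the Liouville measure. In negative curvature, the quantum unique ergodicity (QUE) conjecture of Rudnick-Sarnak \cite{RS} predicts this for all eigenfunctions.

QUE is one consequence of a much stronger prediction of Berry \cite{Be}, which we state in the form of Abert-Bergeron-Le Masson \cite{ABL} and Ingremeau \cite{I}. Choose a point $x\in\M$ and an orthonormal frame at $x$ uniformly at random, and put
\[F_j(y)=u_j\left(\exp_x\left(y/\lambda_j\right)\right)\quad\text{for }y\in\R^2.\]
The laws of these random functions are tight in $C^\infty(\R^2)$. A limit in law $F$ of a subsequence is called a \textit{local weak limit}. It is stationary, satisfies $\E F(0)^2\le1$, and solves $\nabla^2F+F=0$. Let $\sigma$ be the uniform probability measure on the unit circle $\Sb\subset\R^2$. The \textit{Gaussian random wave} is the centered stationary Gaussian field with spectral measure $\sigma$, i.e., with covariance $J_0(|y-y'|)$.

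\begin{conj}[The random wave conjecture]
If $\M$ is negatively curved and the $u_j$ are eigenfunctions, then $F_j$ converges in law to the Gaussian random wave.
\end{conj}

The conjecture makes two assertions. The first is quadratic in $u_j$: near most points, the energy is spread evenly over all directions. The second is that the field is Gaussian, which concerns correlations of every order. Semiclassical measures and Egorov's theorem only see quadratic quantities. The purpose of this paper is to show that, for almost every metric, the second assertion follows from the first. In summary:
\begin{itemize}
\item The part of any local weak limit that has continuous spectrum is Gaussian (Theorem \ref{thm:main}).
\item The random wave conjecture is equivalent to equidistribution at the Planck scale (Theorem \ref{thm:equiv}).
\item It also follows from QUE and the convergence of one number, the fourth moment (Theorem \ref{thm:fourth}).
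\end{itemize}

We first specify the measure on metrics. Fix any smooth metric $g_0$ on $\M$ and any $\ve>0$. Let $\psi\in C_0^\infty((-3,3))$ satisfy $0\le\psi\le1$ and $\psi=1$ on $[-2,2]$. For each integer $\nu\ge\nu_0(g_0)$, take a maximal $2^{-\nu}$-separated set $\{x_{\nu,k}\}_k$ in $(\M,g_0)$, and put
\begin{equation}\label{eq:metric}
g_\omega=\exp\left(2\ve\sum_{\nu\ge\nu_0}2^{-\nu^2}\sum_k\omega_{\nu,k}\psi_{\nu,k}\right)g_0,\quad\text{where }\psi_{\nu,k}(x)=\psi\left(2^\nu d_{g_0}(x,x_{\nu,k})\right).
\end{equation}
Here, the $\omega_{\nu,k}$ are independent and uniform on $[-1,1]$. The metrics $g_\omega$ form a compact family in $C^\infty$. They are negatively curved if $g_0$ is and $\ve$ is small, but our theorems need no assumption on the curvature.

\begin{thm}[Structure of local weak limits]\label{thm:main}
For almost every $\omega$, the following holds on $(\M,g_\omega)$. Let $F$ be any local weak limit of any high-frequency sequence. Then in almost every ergodic component of $F$ under translations,
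\[F(y)=\sum_\theta a_\theta e^{i\theta\cdot y}+F^c(y).\]
Here, the sum runs over the atoms $\theta\in\Sb$ of the spectral measure of that component, and $F^c$ is a centered Gaussian field with atomless spectral measure, independent of the sum.
\end{thm}

The two terms correspond to the regular and the irregular wave functions of \cite{Be}, and the theorem says that there is no third kind. The exceptional set of $\omega$ does not depend on the sequence. Thus, $u_j$ may be chosen anywhere on the unit sphere of $E_{\lambda_j}$ with full knowledge of the metric.

In the rest of the introduction, $g=g_\omega$ is a metric for which Theorem \ref{thm:main} holds.

\begin{thm}[The random wave conjecture and equidistribution at the Planck scale]\label{thm:equiv}
For a high-frequency sequence, the following are equivalent.
\begin{enumerate}[(i)]
\item $F_j$ converges in law to the Gaussian random wave.
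\item For each $y\in\R^2$,
\begin{equation}\label{eq:Planck}
\lim_{K\to\infty}\limsup_{j\to\infty}\E\left|\frac{1}{\pi K^2}\int_{|z|\le K}F_j(z)F_j(z+y)\,dz-J_0(|y|)\right|=0.
\end{equation}
\end{enumerate}
\end{thm}

Condition \eqref{eq:Planck} asks for equidistribution in the phase space over most balls whose radius is a large fixed number of wavelengths. The next theorem replaces it by ordinary equidistribution and one moment.

\begin{thm}[A fourth moment theorem]\label{thm:fourth}
Suppose that a high-frequency sequence is equidistributed in the phase space. Then
\[\liminf_{j\to\infty}\int_\M u_j^4\,dm\ge3.\]
If $\int_\M u_j^4\,dm\to3$, then $F_j$ converges in law to the Gaussian random wave. In particular, the value distribution of $u_j$ tends to the standard normal distribution.
\end{thm}

The inequality holds for every metric; see Proposition \ref{prop:fourth}. Theorem \ref{thm:main} also has consequences that involve no equidistribution.

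\begin{cor}\label{cor:nodal}
Suppose that $F_j\to F$ in law. Then either $F$ is almost surely a sum of countably many plane waves, or $\|u_j\|_{L^\infty(\M)}\to\infty$ and, for some $c>0$ and all large $j$, $u_j$ has at least $c\lambda_j^2$ nodal domains.
\end{cor}

\begin{rmk}[What is not proved]
We do not prove \eqref{eq:Planck}, so we do not prove the random wave conjecture. For eigenfunctions, our results leave open that a limit contains plane waves, or that mass escapes to sets of small area, and so they do not show that $F^c\ne0$. They show that the first assertion of the conjecture is the only one left to prove. Also, Theorem \ref{thm:main} says nothing about a prescribed metric, such as a hyperbolic one. For these metrics, we only have Theorem \ref{thm:inverse} and Proposition \ref{prop:fourth}.
\end{rmk}

\begin{rmk}[Outline of the proof]
The dimension of $E_\lambda$ is typically of order $\lambda$, while only $\lambda^{o(1)}$ of the parameters in \eqref{eq:metric} affect waves of frequency $\lambda$. So a union bound over a net in $E_\lambda$ cannot work. We reduce the size of the net in three steps.

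First, a stationary wave with continuous spectrum is Gaussian if it can be revealed in small steps along a translation invariant filtration (Proposition \ref{prop:criterion}).

Second, we construct such a filtration from $u_j$. On a square, consider the part of $u_j$ that can be predicted by a short program. On a square that is a few wavelengths wide, this is all of $u_j$. When the side of a square is halved, the predictable mass per unit area grows at most by a bounded factor. Hence, if nothing is predictable on the initial square, there is an intermediate scale at which a small but definite part is. We subtract this part and repeat. The result is an inverse theorem with a list of only $\exp(\lambda^{o(1)})$ test functions (Theorem \ref{thm:inverse}).

Third, the list of a square depends only on the metric near that square. The randomness of the metric between the squares then rules out a correlation with these lists (Proposition \ref{prop:random}).
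\end{rmk}

We next discuss earlier work on equidistribution in Section \ref{sec:QUE}, earlier work on Gaussian statistics in Section \ref{sec:RW}, and the origin of our tools in Section \ref{sec:tools}.

\subsection{Equidistribution}\label{sec:QUE}
In negative curvature, a full density subsequence of any eigenbasis is equidistributed in the phase space by the quantum ergodicity theorem; see Zworski \cite[Chapter 15]{Zw}. Anantharaman \cite{A} and Dyatlov-Jin \cite{DJ} constrained the remaining semiclassical measures, and Lindenstrauss \cite{L} proved QUE for Hecke eigenfunctions on compact arithmetic surfaces. Han \cite{Han2} recently showed that, on compact hyperbolic surfaces, QUE is equivalent to an Egorov property at the Ehrenfest time. That work prompted our question of how much of the random wave conjecture is already contained in statements about matrix elements. Our proofs do not use its results.

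In balls of logarithmically small radius, equidistribution along full density subsequences is due to Han \cite{Han1} and Hezari-Rivi\`ere \cite{HR}. Equidistribution in most balls near the Planck scale was studied by Granville-Wigman \cite{GW} on the torus, and by Humphries \cite{Hu} on the modular surface.

\subsection{Gaussian statistics}\label{sec:RW}
Little is known for individual eigenfunctions on a fixed curved surface. Wang-Zhang \cite{WZ} recently proved that the cubic moment tends to zero when the curvature is non-zero almost everywhere. Buttcane-Khan \cite{BK} computed the fourth moment of Hecke-Maass forms under the generalized Lindel\"of hypothesis. Gaussian local limits are known for certain toral eigenfunctions by Bourgain \cite{Bo} and Buckley-Wigman \cite{BW}; see Sartori \cite{Sa} for the roles of the atomic and continuous spectrum there. Ingremeau-Rivera \cite{IR} and Ingremeau-Vogel \cite{IV} obtained Gaussian limits for propagated Lagrangian states, using a generic phase and a random perturbation depending on $\lambda$, respectively. In these two papers, the wave is given by an explicit formula, which is not available for eigenfunctions.

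The closest analogue of Theorem \ref{thm:main} that we know is the theorem of Backhausz-Szegedy \cite{BS}. They proved that all almost eigenvectors of random regular graphs are Gaussian, with a variance that is allowed to vanish. Their entropy method draws on the randomness of all the edges, whereas a smooth metric has very few effective parameters.

\subsection{The tools}\label{sec:tools}
Lemma \ref{lemma:L4} is a stationary, vector-valued form of Zygmund's $L^4$ inequality \cite{Zy}, and its proof uses a Whitney decomposition as in Tao-Vargas-Vega \cite{TVV}. Approximation by functions of low complexity through an energy increment comes from Frieze-Kannan \cite{FK} and Trevisan-Tulsiani-Vadhan \cite{TTV}. We combine it with a Calder\'on-Zygmund stopping time. Perturbations that change the phases of waves but not their trajectories are used in \cite{IV}. That a spectral condition can force a process to be Gaussian goes back to Foia\c{s}-Str\u{a}til\u{a} \cite{FS}, and the name of Theorem \ref{thm:fourth} refers to Nualart-Peccati \cite{NP}.

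Curvature of the set of frequencies does not by itself force Gaussian statistics. The theta sums $N^{-1/2}\sum_{n\le N}e^{2\pi i(nx+n^2t)}$ have frequencies spread along a parabola, yet their limiting distribution has heavy tails; see Marklof \cite{Ma}. These sums have very short descriptions, which is the kind of obstruction that our inverse theorem isolates. We do not know whether there are such examples for the circle.

\subsection*{Organization of the paper}
Section \ref{sec:pre} collects the facts about stationary waves and proves a Hilbert-Schmidt estimate; Section \ref{sec:mart} gives the martingale criterion; Section \ref{sec:inverse} proves the inverse theorem; Section \ref{sec:random} treats the random metrics and proves Theorem \ref{thm:main}; Section \ref{sec:Berry} proves Theorems \ref{thm:equiv} and \ref{thm:fourth} and Corollary \ref{cor:nodal}.

\section{Preliminaries}\label{sec:pre}
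In this section, we fix the terminology for stationary fields and prove the one estimate on the Laplacian that the inverse theorem needs.

\subsection{Stationary waves}\label{sec:waves}
A \textit{stationary system} is a standard probability space with a measure preserving action of $\R^2$. For a random variable $f$, we write $f(y)$ for its translate by $y$, and call $y\mapsto f(y)$ its path. If $f\in L^2$, then its spectral measure $\rho_f$ is defined by $\E f(y)\ol f=\int e^{iy\cdot\xi}\,d\rho_f$, and $\alpha(D)f$ is defined by the spectral theorem for bounded Borel $\alpha$. The \textit{spectrum} of $f\in L^1$ is the smallest closed set that almost surely supports the Fourier transform of the path. If $f,f'\in L^2$ have compact spectra, then the spectrum of $ff'$ lies in their sum. A \textit{wave} is an $f\in L^2$ with spectrum in $\Sb$.

We index the ergodic components by $\iota$, and write $\E_\iota$, $\|\cdot\|_\iota$, $\rho_f^\iota$ for the expectation, the $L^2$ norm, and the spectral measure in a component. We regard these as invariant random variables. In each component, let $f^p$ be the conditional expectation of $f$ on the Kronecker factor, and let $f^c=f-f^p$. Equivalently, $f^p$ is the spectral projection of $f$ to the atoms of $\rho_f^\iota$. So if $f$ is a wave, then $f^p$ is a sum of countably many plane waves. By the ergodic theorem, $\rho_f^\iota$ is a function of the path of $f$. Hence, so is $f^c$.

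\begin{defn}
A real wave $F$, or its law, is \textit{Gaussian modulo plane waves} if $F^c$ is a centered Gaussian field in almost every ergodic component.
\end{defn}

A Gaussian field with atomless spectral measure is weakly mixing, and is therefore independent of the Kronecker factor. So this property is exactly the conclusion of Theorem \ref{thm:main}. By the uniqueness of the ergodic decomposition, it is preserved by rotations, by mixtures, and by passing to an absolutely continuous stationary law.

For each integer $q\ge8$, fix $\alpha_{q,1},\dots,\alpha_{q,q}\in C_0^\infty(\R^2\setminus\{0\})$ with values in $[0,1]$ and with sum $1$ on $\Sb$, such that $\alpha_{q,i}$ is supported where $|\arg\xi-2\pi i/q|\le2\pi/q$. We call $(\alpha,\beta)=(\alpha_{q,i},\alpha_{q,l})$ a \textit{transversal pair} if no line through the origin meets both supports. For each $i$, this fails for only $O(1)$ values of $l$.

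\subsection{A Hilbert-Schmidt estimate}\label{sec:HS}
Let $\T=(\R/16\Z)^2$ and $Q_0=[0,1]^2\subset\T$. For a square $Q$, we write $\ell(Q)$ for its side, $|Q|$ for its area, and $aQ$ for its concentric dilate. The norms $\|\cdot\|$ and $\|\cdot\|_X$ are those of $L^2(\T)$ and $L^2(X)$ for the Lebesgue measure.

Let $\Delta_V$ be the Laplacian of $e^{2V}|dx|^2$, where $V$ is small in $C^\infty(\T)$. Fix a real even Schwartz function $\chi$ with $\chi(0)=1$ and $\supp\hat\chi\subset[-\frac14,\frac14]$. For $\lambda^{-1}\le r\le1$, put
\[S_r=\chi\left(r(\sqrt{\Delta_V}-\lambda)\right)+\chi\left(r(\sqrt{\Delta_V}+\lambda)\right).\]
These operators are real and uniformly bounded. By the finite speed of propagation, the kernel of $S_r$ is supported in $|x-x'|\le r/2$. By the spectral theorem,
\begin{equation}\label{eq:Sr}
\|(1-S_r)u\|\le\frac{Cr}{\lambda}\left\|(\Delta_V-\lambda^2)u\right\|+\frac{C}{\lambda r}\|u\|\quad\text{and}\quad\left\|(\Delta_V-\lambda^2)S_ru\right\|\le\frac{C\lambda}{r}\|u\|.
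\end{equation}
Given a transversal pair $(\alpha,\beta)$ and $y\in\R^2$, write
\[Af=\alpha(D/\lambda)f\quad\text{and}\quad Bf=\left(\beta(D/\lambda)f\right)(\cdot+y/\lambda).\]

\begin{lemma}\label{lemma:HS}
There is $C=C(\alpha,\beta)$, independent of $y$, such that if $V$ is small enough in terms of $(\alpha,\beta)$, then
\begin{equation}\label{eq:HS}
\left\|(BS_r)^*\,m\,AS_r\right\|_{\mathrm{HS}}\le Cr^{-1}\|m\|\quad\text{for }m\in L^2(\T).
\end{equation}
Consequently,
\begin{equation}\label{eq:bilinear}
\left\|AS_rf\cdot\ol{BS_rf}\right\|\le Cr^{-1}\|f\|^2\quad\text{for }f\in L^2(\T).
\end{equation}
\end{lemma}

\begin{proof}
Using the Riemannian measure on the domain of $S_r$ changes the Hilbert-Schmidt norm by a bounded factor. The kernel of $S_rS_r^*$ is then that of $S_r^2$. Let $d=d(x,x')$ be the Riemannian distance. This kernel vanishes for $d>r/2$ and is $O(\lambda/r)$ everywhere. For $d\ge\lambda^{-1}$, it equals
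\[\frac\lambda r\left(\sum_\pm a_\pm(x,x')e^{\pm i\lambda d}+O\left((\lambda d)^{-\infty}\right)\right),\quad\text{where }\left|\partial_x^\gamma a_\pm\right|\le C_\gamma d^{-|\gamma|}.\]
For $r=1$, this is the standard consequence of the Hadamard parametrix; see Sogge \cite[Chapters 2 and 3]{So}. The general case follows by dilating by $r^{-1}$, which keeps the metric in a bounded family and replaces $\lambda$ by $\lambda r$.

Choose closed double cones that contain $\supp\alpha$ and $\supp\beta$ in their interiors and meet only at $0$. Let $\mathcal C_\alpha$ and $\mathcal C_\beta$ be their intersections with the unit disk. The operator $A$ is a convolution with a Schwartz function at the scale $\lambda^{-1}$, and the direction of $\nabla_xd$ is close to that of $x-x'$. Suppose that $x-x'\notin\mathcal C_\alpha$. We cut the convolution off smoothly at distance $c|x-x'|$ from $x$ and integrate by parts. This shows that the kernel of $AS_rS_r^*$ is $O(\lambda r^{-1}(1+\lambda|x-x'|)^{-\infty})$ at $(x,x')$. After one more convolution in $x'$, the kernel $K_A$ of $AS_rS_r^*A^*$ satisfies
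\[|K_A(x,x')|\le C\lambda r^{-1}\left(1+\lambda\dist(x-x',\mathcal C_\alpha)\right)^{-3}.\]
The kernel $K_B$ satisfies the same bound with $\mathcal C_\beta$, since the translation by $y/\lambda$ does not change $x-x'$. As $\dist(z,\mathcal C_\alpha)+\dist(z,\mathcal C_\beta)\ge c|z|$, the square of the left-hand side of \eqref{eq:HS} is at most
\[C\iint|m(x)m(x')|\,|K_A(x,x')K_B(x',x)|\,dxdx'\le\frac{C\lambda^2}{r^2}\iint\frac{|m(x)m(x')|}{(1+\lambda|x-x'|)^3}\,dxdx'\le\frac{C}{r^2}\|m\|^2.\]
Finally, \eqref{eq:bilinear} follows from \eqref{eq:HS} by duality in $m$.
\end{proof}

\section{A martingale criterion}\label{sec:mart}
In this section, we show that a wave which can be revealed in small steps is Gaussian modulo plane waves. Only Euclidean stationary systems appear here.

\subsection{A fourth moment estimate}
\begin{lemma}\label{lemma:L4}
Let $f_1,\dots,f_n$ be real waves with atomless spectral measures in an ergodic system. Suppose that $\E f_k(y)f_l=0$ for all $y$ and all $k\ne l$. Then, with an absolute constant $C$,
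\[\E\left|\sum_k\left(f_k^2-\E f_k^2\right)\right|^2\le C\sum_k\|f_k\|_{L^2}^4.\]
In particular, $\|f_k\|_{L^4}\le C\|f_k\|_{L^2}$.
\end{lemma}

\begin{proof}
For a dyadic arc $I\subset\Sb$, write $f_{k,I}=1_I(D)f_k$ and $\rho_k=\rho_{f_k}$. Call two dyadic arcs $I,J$ of the same length \textit{near} if the closure of $I$ meets that of $J$ or $-J$. Call $(I,J)$ a \textit{Whitney pair} if they are not near but their parents are. We proceed in three steps.

\textit{Step 1}. We show that for a Whitney pair, $W_{I,J}=\sum_kf_{k,I}f_{k,J}$ satisfies
\begin{equation}\label{eq:Whitney}
\E|W_{I,J}|^2\le C\sum_k\rho_k(I)\rho_k(J).
\end{equation}
Let $s$ be the length of $I$, and let the $y_1$-axis point into $I$. Fix a non-zero real Schwartz function $w_0$ with $\hat w_0$ supported in the unit disk. Put $w(y)=w_0(sy_1/R,y_2/R)$ and $v=R^2/s$. For large $R$, the Fourier transforms of the paths $wf_{k,I}$ and $wf_{k,J}$ are supported within $O(s/R)$ of arcs slightly longer than $I$ and $J$. Translates of these arcs, or of their reflections, cross at angles comparable to $s$. So their neighborhoods meet in area $O(s/R^2)=O(v^{-1})$. By Plancherel's theorem and the Cauchy-Schwarz inequality in the convolution integral,
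\[\frac1v\int w^4|W_{I,J}|^2\,dy\le C\sum_{k,l}\left(\frac1v\int w^2f_{k,I}\ol{f_{l,I}}\,dy\right)\left(\frac1v\int w^2f_{k,J}\ol{f_{l,J}}\,dy\right).\]
Replace $|W_{I,J}|^2$ by $\min\{|W_{I,J}|^2,T\}$, let $R\to\infty$ by the mean ergodic theorem, and then let $T\to\infty$. The terms with $k\ne l$ tend to $0$, and \eqref{eq:Whitney} follows.

The spectrum of $W_{I,J}$ lies in the closure of $I+J$, which does not contain $0$. A non-zero vector is an ordered sum of two unit vectors in at most two ways, so these sets have bounded overlap. Hence, the sum $W$ of all the $W_{I,J}$ converges in $L^2$, with
\begin{equation}\label{eq:W}
\E W=0\quad\text{and}\quad\E|W|^2\le C\sum_k\|f_k\|_{L^2}^4.
\end{equation}

\textit{Step 2}. Let $f$ be one of the $f_k$, and let $I_0$ be a short dyadic arc. We show that
\begin{equation}\label{eq:arc}
\|f_{I_0}\|_{L^4}\le C\|f_{I_0}\|_{L^2}.
\end{equation}
Let $W'$ be the sum of $f_If_J$ over the Whitney pairs with $I\subset I_0$ and $J\subset-I_0$. By Step 1, $\|W'\|_{L^2}\le C\|f_{I_0}\|_{L^2}^2$. The difference between $|f_{I_0}|^2=f_{I_0}f_{-I_0}$ and the partial sum over arcs of length at least $s$ is a sum over near pairs, and has spectrum in $|\xi|\le Cs$. Letting $s\to0$, we see that $|f_{I_0}|^2-W'\in L^1$ has spectrum in $\{0\}$. Such a function is invariant, because the functions whose Fourier transforms vanish near $0$ are dense among the functions of integral zero in $L^1(\R^2)$. So it equals the constant $\E|f_{I_0}|^2$. This gives \eqref{eq:arc}.

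\textit{Step 3}. The difference between $\sum_kf_k^2$ and the partial sum of $W$ over arcs of length at least $s$ is a sum over near pairs of length $s$. The pairs in which $I$ touches $-J$ contribute a function with spectrum in $|\xi|\le Cs$. For the other near pairs, the sets $I+J$ have bounded overlap. By \eqref{eq:arc}, their contribution for each $k$ has squared $L^2$ norm at most $C\sum_I\rho_k(I)^2$, which tends to $0$ with $s$ as $\rho_k$ has no atoms. Hence, $\sum_kf_k^2-W$ has spectrum in $\{0\}$ and is constant. The lemma follows from \eqref{eq:W}.
\end{proof}

\subsection{The criterion}
\begin{prop}\label{prop:criterion}
Let $F$ be a real wave. Suppose that for each small $\delta>0$, some stationary system contains a copy of $F$ and real waves $G_0=0,G_1,\dots,G_n$ with the following properties. Write $R_k=F-G_k$ and $Y_k=G_k-G_{k-1}$, and let $\Fc_k$ be generated by the paths of $G_0,\dots,G_k$. For each transversal pair $(\alpha,\beta)$, and with constants independent of $\delta$,
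\begin{enumerate}[(i)]
\item $\E\left[\alpha(D)R_k(0)\,\ol{\beta(D)R_k(y)}\,\middle|\,\Fc_k\right]=0$ for $1\le k\le n$ and $y\in\R^2$;
\item $\sum_k\E\left[\|\alpha(D)Y_k\|_\iota^2\,\|\beta(D)Y_k\|_\iota^2\right]\le C_{\alpha,\beta}\,\delta^{\frac12}$;
\item $\E|R_n|\le C\delta^{\frac14}$.
\end{enumerate}
Then $F$ is Gaussian modulo plane waves.
\end{prop}

\begin{proof}
Write $\alpha_i=\alpha_{q,i}$ and $I_i=\Sb\cap\supp\alpha_i$.

\textit{Step 1}. We show that in almost every ergodic component,
\begin{equation}\label{eq:martingale}
G_k^c=\E_\iota\left[F^c\,\middle|\,\Fc_k\right].
\end{equation}
This is clear for $k=0$. Let $k\ge1$, and let $m$ be $\Fc_k$-measurable with $\|m\|_\iota\le1$. Put $c_\alpha=\E_\iota[\ol m\,\alpha(D)R_k]$. If $m$ is bounded and $(\alpha,\beta)$ is transversal, then the mean ergodic theorem and (i) give
\[\E\left[c_\alpha\ol{c_\beta}\right]=\lim_{K\to\infty}\frac{1}{\pi K^2}\int_{|y|\le K}\E\left[\ol m\,m(y)\,\alpha(D)R_k(0)\,\ol{\beta(D)R_k(y)}\right]dy=0.\]
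This extends to unbounded $m$ by truncation, since $|c_\alpha|\le\|R_k\|_\iota$. As $|c_{\alpha_i}|^2\le\rho_m^\iota(I_i)\rho_{R_k}^\iota(I_i)$, we obtain
\[\E\left|\E_\iota\left[\ol mR_k\right]\right|^2=\E\left|\sum_ic_{\alpha_i}\right|^2\le C\sum_i\E|c_{\alpha_i}|^2\le C\,\E\left[\max_i\rho_m^\iota(I_i)\,\|R_k\|_\iota^2\right].\]
Take $m=m_0^c$, where $m_0$ is $\Fc_k$-measurable and $|m_0|\le1$. Then the right-hand side tends to $0$ as $q\to\infty$ by dominated convergence. So $\E_\iota[\ol{m_0}R_k^c]=\E_\iota[\ol{m_0^c}R_k]=0$. Since $\Fc_k$ is countably generated and $G_k^c$ is $\Fc_k$-measurable, this proves \eqref{eq:martingale}.

The $\sigma$-algebras $\Fc_k$ are translation invariant. Hence, in almost every component, the $Y_k^c$ and all their translates are martingale differences. In particular, $\sum_k\rho_{Y_k^c}^\iota\le\rho_{F^c}^\iota$.

\textit{Step 2}. We show that $\Sigma=\sum_k\|Y_k^c\|_\iota^4$ tends to $0$ in probability as $\delta\to0$. We use $\|Y_k^c\|_\iota^2\le C\sum_i\|\alpha_i(D)Y_k^c\|_\iota^2$ and separate the transversal pairs from the others:
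\[\Sigma\le C\sum_{(\alpha_i,\alpha_l)\text{ transversal}}\ \sum_k\|\alpha_i(D)Y_k\|_\iota^2\|\alpha_l(D)Y_k\|_\iota^2+C\max_i\rho_{F^c}^\iota(I_i)\,\|F^c\|_\iota^2.\]
The law of the last term depends only on $q$ and the law of $F$, and this term tends to $0$ as $q\to\infty$. For fixed $q$, the first term tends to $0$ by (ii).

\textit{Step 3}. Fix finitely many rational $t_l$ and $y_l$, and put
\[X=\sum_lt_lF^c(y_l),\quad\xi_k=\sum_lt_lY_k^c(y_l),\quad\text{and}\quad s^2=\sum_k\E_\iota\xi_k^2.\]
In almost every component, Lemma \ref{lemma:L4} gives
\[\sum_k\E_\iota\xi_k^4+\E_\iota\left|\sum_k\xi_k^2-s^2\right|^2\le C\Sigma,\]
with $C$ depending on the $t_l$. By the theorem of Heyde-Brown \cite{HB}, the Kolmogorov distance from a normalized martingale $s^{-1}\sum_k\xi_k$ to the standard normal law is bounded by a constant times the fifth root of $s^{-4}$ times the left-hand side. So this distance is $O((\Sigma/s^4)^{1/5})$.

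Moreover, the $L^4$ bound in Lemma \ref{lemma:L4} and H\"older's inequality give
\[\|R_n^c\|_\iota\le C\,\E_\iota|R_n^c|\le2C\,\E_\iota|R_n|.\]
So $\|X-\sum_k\xi_k\|_\iota\to0$ in probability by (iii). Therefore, on the event $\|X\|_\iota>0$, the Kolmogorov distance from the law of $X/\|X\|_\iota$ in the component to the standard normal law tends to $0$ in probability. The distribution of this distance does not depend on $\delta$, so the distance vanishes almost surely. There are countably many choices of $t_l$ and $y_l$, which completes the proof.
\end{proof}

\section{The inverse theorem}\label{sec:inverse}
In this section, we prove a deterministic statement in the setting of Section \ref{sec:HS}. After a dilation, it applies to small squares in isothermal coordinates on any surface. For a large integer $\lambda$, put
\[H=H(\lambda)=\exp\left((\log\log\lambda)^3\right)\quad\text{and}\quad N=2^{\lfloor(\log\log\lambda)^2\rfloor}.\]
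Thus, every fixed power of $\log\lambda$ is $o(N)$, every fixed power of $N$ is $o(H)$, and $H=\lambda^{o(1)}$.

\begin{thm}[Inverse theorem]\label{thm:inverse}
For each $V\in C^\infty(\T)$ and each large integer $\lambda$, there is a list $\Lc(V,\lambda)$ of at most $e^{H(\lambda)}$ functions $Q_0\to[-1,1]$, depending measurably on $V$, with the following property. Suppose that $V_j\to0$ in $C^\infty(\T)$, that $\lambda_j\to\infty$, and that the real functions $u_j$ on $\T$ satisfy
\begin{equation}\label{eq:hyp}
\|u_j\|+\lambda_j^{-1}\left\|(\Delta_{V_j}-\lambda_j^2)u_j\right\|=O(1)\quad\text{and}\quad\max_{v\in\Lc(V_j,\lambda_j)}\left|\int_{Q_0}u_jv\,dx\right|\to0.
\end{equation}
Let $x$ be uniform in $Q_0$. Then every limit in law in $C(\R^2)$ of $y\mapsto u_j(x+y/\lambda_j)$ is Gaussian modulo plane waves.
\end{thm}

We drop the index $j$, and denote the limit by $F$. Fix $0<\delta<\frac{1}{16}$. We construct the waves required in Proposition \ref{prop:criterion}. Constants may depend on $\delta$, except for $C_0$ and $C_{\alpha,\beta}$.

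\subsection{Programs}
A \textit{program} is a finite sequence of functions in $L^2(\T)$. Each entry is the constant $1$, or is obtained from earlier entries by one of the following operations, which we call a \textit{step}.
\begin{enumerate}[(1)]
\item Addition; multiplication by a Gaussian rational of height at most $\lambda^4$; and the maps sending $f$ to $\Rer f$, $f/\|f\|$, $e^{i\Rer f}$, and $\sgn\Rer f$.
\item Multiplication by $1_Q$ or $1_{3Q}$, where $Q\subset Q_0$ is a dyadic square of side at least $\lambda^{-2}$.
\item The operators $S_r$ and $S_r^*$ for dyadic $r\in[\lambda^{-1},1]$; and the translation by $y/\lambda$, where $y\in\Q^2$ has height at most $\lambda$.
\item The map sending $m$ to the $i$-th right singular vector of $(BS_r)^*mAS_r$. Here, $i\le\lambda$, $r$ is as in (3), and $(\alpha,\beta,y)$ is among the first $\lambda$ members of a fixed enumeration of the transversal pairs and rational points. The singular vectors are chosen by a Borel selection.
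\end{enumerate}
There are $\lambda^{O(1)}$ operations, and none of them involves $u$. Let $\Lc(V,\lambda)$ consist of the restrictions to $Q_0$ of the entries with values in $[-1,1]$ in programs of length at most $H^{\frac12}$. There are at most $\exp(O(H^{\frac12}\log\lambda))\le e^H$ of them.

\subsection{The stopping time construction}
Put
\[n=\lceil\delta^{-\frac32}\rceil\quad\text{and}\quad b_k=N^{6n-4k},\]
and let $r_k$ be the dyadic number with $N^{n+1-k}\le\lambda r_k<2N^{n+1-k}$. We construct successively finer partitions $\Qc_0=\{Q_0\},\Qc_1,\dots,\Qc_n$ of $Q_0$ into dyadic squares, where the squares of $\Qc_k$ have side at least $r_k$. To each $Q\in\Qc_k$, we attach a program $\pi_Q$ that extends the programs of its ancestors. It contains a real function $P_Q$ supported in $3Q$ such that
\begin{equation}\label{eq:U}
\left|\int_{3Q}(u-P_Q)v\,dx\right|\le\frac{\ell(Q)}{N}\|v\|_{3Q}\quad\text{for all real $v$ obtainable from $\pi_Q$ in $b_k$ steps}.
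\end{equation}
The programs $\pi_Q$ are chosen with knowledge of $u$.

We achieve \eqref{eq:U} by the following \textit{greedy procedure}. Suppose that a program contains a real function $P$ supported in $3Q$, and that \eqref{eq:U} fails for $P$ and some $v$. Append the steps that produce $v$, and replace $P$ by
\[P\pm\frac{\ell(Q)}{N}\frac{1_{3Q}v}{\|v\|_{3Q}}.\]
One such round takes at most $b_k+4$ steps. With the right sign, it lowers $\|u-P\|_{3Q}^2$ by at least $N^{-2}|Q|$. So the procedure terminates.

For $Q_0$, we start from $P=0$. There are $O(N^2)$ rounds, so $\pi_{Q_0}$ has length $N^{O(1)}$, and $\sgn P_{Q_0}$ belongs to $\Lc(V,\lambda)$. By \eqref{eq:hyp} and \eqref{eq:U},
\begin{equation}\label{eq:top}
\int_{Q_0}|P_{Q_0}|\,dx=\int_{Q_0}u\sgn P_{Q_0}\,dx+O(N^{-1})\to0.
\end{equation}
This is the only use of the second hypothesis in \eqref{eq:hyp}.

Suppose that $\Qc_k$ is constructed. Fix $\hat Q\in\Qc_k$ and write $R=u-P_{\hat Q}$. For $\ell\ge r_{k+1}$, put
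\[b(\ell)=N^3b_{k+1}\log_2\left(2\ell/r_{k+1}\right),\quad\text{so that }b(2\ell)=b(\ell)+N^3b_{k+1}\text{ and }b(1)\le b_k.\]
Consider the dyadic squares $Q\subset\hat Q$ with $\ell(Q)\ge r_{k+1}$. Call $Q$ \textit{heavy} if there is a real $v\ne0$, supported in $Q$ and obtainable from $\pi_{\hat Q}$ in $b(\ell(Q))$ steps, such that
\[\left|\int Rv\,dx\right|\ge\delta^{\frac12}\ell(Q)\|v\|.\]
We call $v$ a witness. Call $Q$ \textit{marked} if it is heavy or touches a heavy square of the same size. The squares of $\Qc_{k+1}$ in $\hat Q$ are the maximal marked squares, together with the squares of side $r_{k+1}$ that lie in no marked square. By \eqref{eq:U} for $\hat Q$, and since $r_{k+1}=r_k/N$, all of them satisfy
\begin{equation}\label{eq:small}
\ell(Q)\le\delta^{-\frac12}N^{-1}\ell(\hat Q).
\end{equation}
For each such $Q$, we start from $\pi_{\hat Q}$, append a witness if $Q$ is heavy, and run the greedy procedure from $P=1_{3Q}P_{\hat Q}$ with $b_{k+1}$ in place of $b_k$. This defines $\pi_Q$ and $P_Q$. We write
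\[Y_Q=P_Q-1_{3Q}P_{\hat Q}.\]
Call $Q$ \textit{interior} if $3Q\subset\hat Q$. By \eqref{eq:small}, the other squares of $\Qc_{k+1}$ have total area $O(N^{-1})$.

The next two lemmas show that the increments are small, and that they nevertheless exhaust $u$.

\begin{lemma}[Small increments]\label{lemma:small}
If $Q\in\Qc_{k+1}$ is interior, then $\|Y_Q\|\le8\delta^{\frac12}\ell(Q)$.
\end{lemma}

\begin{proof}
Write $\ell=\ell(Q)$. The square $3Q$ is covered by four dyadic squares of side $2\ell$ in $\hat Q$, each of which equals or touches the dyadic parent of $Q$. This parent is not marked, so none of the four is heavy.

During the first $N^2$ rounds of the greedy procedure, the restrictions of $Y=P-1_{3Q}P_{\hat Q}$ to these squares are obtainable from $\pi_{\hat Q}$ in $b(\ell)+N^2(b_{k+1}+4)+O(1)\le b(2\ell)$ steps. Hence, $|\int RY\,dx|\le4\delta^{\frac12}\ell\|Y\|$. The total decrease of $\|u-P\|_{3Q}^2$ is therefore
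\[2\int RY\,dx-\|Y\|^2\le8\delta^{\frac12}\ell\|Y\|-\|Y\|^2\le16\delta|Q|<|Q|.\]
So the procedure stops before round $N^2$. Since the decrease is non-negative, $\|Y\|\le8\delta^{\frac12}\ell$.
\end{proof}

Let $P_k=\sum_{Q\in\Qc_k}1_QP_Q$.

\begin{lemma}[Exhaustion]\label{lemma:exhaust}
For large $\lambda$, there is $k<n$ such that $\|u-P_k\|_{L^1(Q_0)}\le C_0\delta^{\frac14}$.
\end{lemma}

\begin{proof}
Put $e_k=\|u-P_k\|_{Q_0}^2$, so that $e_0\le\|u\|^2\le C_0$. Let $Q\in\Qc_{k+1}$. By \eqref{eq:U} with $v=1_QY_Q$,
\[\|u-P_{\hat Q}\|_Q^2-\|u-P_Q\|_Q^2\ge\|Y_Q\|_Q^2-\frac{2\ell(Q)}{N}\|Y_Q\|_Q\ge\frac12\|Y_Q\|_Q^2-\frac{2|Q|}{N^2}.\]
If $Q$ is heavy, then \eqref{eq:U} applied to the witness gives $\|Y_Q\|_Q\ge(\delta^{\frac12}-N^{-1})\ell(Q)$. Hence, if $a_k$ is the total area of the heavy squares in $\Qc_{k+1}$, then
\[e_k-e_{k+1}\ge\frac{\delta a_k}{4}-\frac{2}{N^2}.\]
So $e_k\le C_0$ for all $k$, and $a_k\le C_0/(n\delta)\le C_0\delta^{\frac12}$ for some $k<n$. We fix this $k$.

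The marked squares of $\Qc_{k+1}$ have total area at most $25a_k$. Indeed, a maximal marked square that is not heavy touches a heavy square of its own size. The latter is either maximal marked, or lies in a maximal marked square of at least twice the side. Repeating this, we reach a heavy square $Q^*\in\Qc_{k+1}$. The sides of the preceding squares add up to at most $2\ell(Q^*)$, so the first one lies in $5Q^*$. By the Cauchy-Schwarz inequality, the marked squares contribute at most $C_0\delta^{\frac14}$ to $\|u-P_k\|_{L^1(Q_0)}$.

It remains to treat the squares $Q$ of side $r_{k+1}$ that are not heavy. By \eqref{eq:hyp}, $\|\nabla u\|=O(\lambda)$. So by the Poincar\'e inequality, there is a step function $u^\flat$ on dyadic squares of side comparable to $(N\lambda)^{-1}$, with values in $\lambda^{-1}\Z$ of size $O(N\lambda)$, such that $\|u-u^\flat\|_{Q_0}=O(N^{-1})$. The function $v=1_Q(u^\flat-P_{\hat Q})$ is obtainable from $\pi_{\hat Q}$ in $O(N^{2n+2})\le b(r_{k+1})$ steps. Since $Q$ is not heavy,
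\[\|v\|^2=\int(u-P_{\hat Q})v\,dx+\int(u^\flat-u)v\,dx\le\left(\delta^{\frac12}\ell(Q)+\|u-u^\flat\|_Q\right)\|v\|.\]
Hence, $\|u-P_{\hat Q}\|_Q\le\delta^{\frac12}\ell(Q)+2\|u-u^\flat\|_Q$. So these squares contribute at most $\delta^{\frac12}+o(1)$.
\end{proof}

We pass to a subsequence on which the index in Lemma \ref{lemma:exhaust} is a constant $n'$, and discard the later partitions.

\subsection{Passing to the limit}
Let $1\le k\le n'$ and $Q\in\Qc_k$. Write $\hat Q$ for the ancestor of $Q$ in $\Qc_{k-1}$, and put
\[S_Q=S_{\ell(Q)}\quad\text{and}\quad f_Q=1_{3Q}(u-P_Q).\]
Note that $N/\lambda\le\ell(Q)\le C/N$. By \eqref{eq:U} with $v=P_Q$,
\begin{equation}\label{eq:PQ}
\|P_Q\|\le\|u\|_{3Q}+\ell(Q)\quad\text{and}\quad\|f_Q\|\le2\|u\|_{3Q}+\ell(Q).
\end{equation}
There are $O(\log\lambda)$ possible sides, so the squares $3Q$, $Q\in\Qc_k$, overlap $O(\log\lambda)$ times.

We claim that the approximants inherit the equation of $u$:
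\begin{equation}\label{eq:reproduce}
\sum_{Q\in\Qc_k}\left(\|(1-S_Q)u\|_Q^2+\|(1-S_Q)P_Q\|_Q^2+\|(1-S_Q)P_{\hat Q}\|_Q^2\right)=O\left(N^{-2}\log\lambda\right).
\end{equation}
To see this, let $Q'\in\Qc_k\cup\Qc_{k-1}$, let $r\le\ell(Q')$ be dyadic with $N/\lambda\le r\le C/N$, and put $T=1_{Q'}(1-S_r)$. The function $v=T^*TP_{Q'}$ is supported in $3Q'$ and is obtainable from $\pi_{Q'}$ in $O(1)$ steps. So \eqref{eq:U} gives
\[\|TP_{Q'}\|^2=\int P_{Q'}v\,dx\le\left(\|Tu\|+CN^{-1}\ell(Q')\right)\|TP_{Q'}\|.\]
Also, $\|(1-S_r)u\|=O(N^{-1})$ by \eqref{eq:Sr}. Summing over $Q'$ and $r$ proves \eqref{eq:reproduce}.

Now choose $x$ uniformly in $Q_0$, and let $Q_k(x)\in\Qc_k$ contain $x$. We discard the event, of probability $O(N^{-\frac12})$, that $x$ is within $N^{\frac12}/\lambda$ of the boundary of some $Q_k(x)$. The \textit{field} of a family $(g_Q)_{Q\in\Qc_k}$ is the random function
\[y\mapsto g_{Q_k(x)}(x+y/\lambda).\]
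By \eqref{eq:PQ}, \eqref{eq:reproduce}, and $e_k\le C_0$, each of the families $(S_QP_Q)$, $(S_Qf_Q)$, $(S_QY_Q)$ satisfies
\begin{equation}\label{eq:tame}
\sum_Q\|g_Q\|_Q^2=O(1)\quad\text{and}\quad\sum_Q\|g_Q\|^2=O(\log^2\lambda).
\end{equation}
Moreover, $\sum_Q\|(\lambda^{-2}\Delta_V-1)S_QP_Q\|^2=O(N^{-2}\log\lambda)$ by \eqref{eq:Sr}. By interior elliptic estimates, the field of $(S_QP_Q)$ is bounded in probability in $H^2_{\mathrm{loc}}(\R^2)$, hence tight in $C(\R^2)$. Along a subsequence, these fields for $k=1,\dots,n'$ converge in law, jointly with that of $u$, to
\[(F,G_1,\dots,G_{n'}).\]
A fixed translation in $y$ changes the squares $Q_k(x)$ with probability $o(1)$, so the limit is stationary. By Fatou's lemma and the approximate equation, the $G_k$ are real waves. Put $G_0=0$, and use the notation of Proposition \ref{prop:criterion}.

On $Q$, we have $S_Qf_Q=S_Q(u-P_Q)$ and $S_QY_Q=S_Q(P_Q-P_{\hat Q})$. So by \eqref{eq:reproduce}, and by \eqref{eq:top} when $k=1$, the fields of $(S_Qf_Q)$ and $(S_QY_Q)$ converge jointly in $L^1_{\mathrm{loc}}(\R^2)$ to $R_k$ and $Y_k$. This convergence is preserved by the multipliers $\alpha(D/\lambda)$, which become $\alpha(D)$ in the limit. Indeed, by \eqref{eq:tame} and Young's inequality, the part $|y|>K$ of the convolution kernel contributes $O(K^{-1})$ in mean square when applied to $1_Qg_Q$. The contribution of $(1-1_Q)g_Q$ is $o(1)$, since $x$ is at distance at least $N^{\frac12}/\lambda$ from its support.

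\begin{proof}[Proof of Theorem \ref{thm:inverse}]
We check the hypotheses of Proposition \ref{prop:criterion} for $G_0,\dots,G_{n'}$. Hypothesis (iii) follows from Lemma \ref{lemma:exhaust} and Fatou's lemma.

For (ii), \eqref{eq:bilinear} and Lemma \ref{lemma:small} give
\[\sum_{Q\in\Qc_k\text{ interior}}\left\|AS_QY_Q\cdot\ol{BS_QY_Q}\right\|^2\le C_{\alpha,\beta}\sum_{Q\in\Qc_k\text{ interior}}\frac{\|Y_Q\|^4}{\ell(Q)^2}\le C_{\alpha,\beta}\,\delta^2.\]
By Fatou's lemma, $\E|\alpha(D)Y_k(0)|^2|\beta(D)Y_k(y)|^2\le C_{\alpha,\beta}\delta^2$ uniformly in $y$. We average over $y$ in a large ball, and use the ergodic theorem and Fatou's lemma again. This gives
\[\E\left[\|\alpha(D)Y_k\|_\iota^2\|\beta(D)Y_k\|_\iota^2\right]\le C_{\alpha,\beta}\,\delta^2.\]
Since $n'\le\delta^{-\frac32}$, (ii) follows.

For (i), we may take $y$ rational, and it suffices to test against
\[m=\exp\left(i\sum_lt_lG_{k_l}(y_l)\right),\quad\text{where }1\le k_l\le k\text{ and }t_l,y_l\text{ are rational}.\]
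For $Q\in\Qc_k$, let $Q^l\in\Qc_{k_l}$ contain $Q$, and put
\[m_Q=1_Q\exp\left(i\sum_lt_l\left(S_{Q^l}P_{Q^l}\right)(\cdot+y_l/\lambda)\right)\quad\text{and}\quad K_Q=(BS_Q)^*m_QAS_Q.\]
By \eqref{eq:HS}, $\|K_Q\|_{\mathrm{HS}}\le C$. So the singular values of $K_Q$ with index above $\lambda$ are $O(\lambda^{-\frac12})$. Each of the first $\lambda$ right singular vectors is obtainable from $\pi_Q$ in $O(1)$ steps. By \eqref{eq:U}, its inner product with $f_Q$ is at most $2\ell(Q)/N$. Hence,
\[\|K_Qf_Q\|\le CN^{-1}\ell(Q)+C\lambda^{-\frac12}\|f_Q\|.\]
Write $Z_Q=AS_Qf_Q\cdot\ol{BS_Qf_Q}$. Since $\sum_Q\|f_Q\|^2=O(\log\lambda)$,
\begin{equation}\label{eq:orth}
\sum_{Q\in\Qc_k}\left|\int_Qm_QZ_Q\,dx\right|=\sum_{Q\in\Qc_k}\left|\langle K_Qf_Q,f_Q\rangle\right|\to0.
\end{equation}

To pass to the limit, we need uniform integrability. For $T\in\N$, let $\eta_T$ be the indicator of the union of the squares with $\|f_Q\|^2\le T|Q|$. By \eqref{eq:bilinear}, the sum of $\|Z_Q\|^2$ over these squares is $O(T^2)$. By \eqref{eq:PQ} and the Hardy-Littlewood maximal inequality, the other squares have total area $O(T^{-1})$. Along a further subsequence, all the $\eta_T(x)$ converge in law jointly with the fields. Then \eqref{eq:orth} gives
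\[\E\left[\eta_T\,m\,\alpha(D)R_k(0)\,\ol{\beta(D)R_k(y)}\right]=0.\]
As $R_k\in L^2$, letting $T\to\infty$ proves (i).
\end{proof}

\section{Random metrics}\label{sec:random}
In this section, we verify the hypothesis of the inverse theorem for almost every metric, and prove Theorem \ref{thm:main}.

\subsection{Random phases}
Cover $\M$ by finitely many closed coordinate squares $\Omega\simeq[0,1]^2$, each contained in an isothermal chart of $g_0$. In such a chart, $g_\omega=e^{2U}|dx|^2$. Fix $\Omega$, and let $r$ be the reciprocal of a large integer. Divide $\Omega$ into squares of side $r$, and split these into $10^4$ classes according to their centers modulo $100r\Z^2$. Fix one class, and let $Z$ be the union of the squares $16Q$ for $Q$ in this class.

Let $\Pi_\lambda$ be the spectral projection of $\sqrt{\Delta_{g_\omega}}$ to $[\lambda-2,\lambda+2]$.

\begin{prop}\label{prop:random}
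For each large integer $\lambda$, let $\mathcal V_\lambda$ be a list of at most $\exp(H(\lambda)^2)$ functions, supported in $\Omega$ and bounded by $1$, which depends measurably on $g_\omega|_Z$. Then almost surely,
\[\limsup_{\lambda\to\infty}\max_{v\in\mathcal V_\lambda}\|\Pi_\lambda v\|_{L^2(\M)}^2\le Cr,\]
where $C$ is independent of $r$.
\end{prop}

\begin{proof}
Put $h=\lambda^{-1}$, and choose $\nu$ so that $\kappa=2^{-\nu}$ is comparable to $H^{-48}$. Then both $\kappa$ and $2^{-\nu^2}$ are $h^{o(1)}$. Distances below refer to $g_0$, to which all the metrics $g_\omega$ are uniformly equivalent.

\textit{Step 1}. We condition on most of the randomness. Call $k$ \textit{active} if $\supp\psi_{\nu,k}$ does not meet $Z$. For active $k$, divide the range of the coefficient $\ve2^{-\nu^2}\omega_{\nu,k}$ into equal intervals of length $2h\Lambda$, where $\kappa^{-2}\le\Lambda\le2\kappa^{-2}$. Condition on the intervals that contain these coefficients, and on all the other coefficients. Then $\mathcal V_\lambda$ is fixed, and
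\[g_\omega=e^{2hw}g',\quad\text{where }w=\Lambda\sum_{k\text{ active}}\zeta_k\psi_{\nu,k}.\]
Here, $g'$ is a fixed metric in our compact family, and the $\zeta_k$ are independent and uniform on $[-1,1]$. All the estimates below are uniform in $g'$ and in $v\in\mathcal V_\lambda$.

\textit{Step 2}. We reduce to an oscillatory integral. Multiplication by $e^{hw}=1+o(1)$ is a unitary equivalence between $h^2\Delta_{g_\omega}$ and the operator $\Ps=e^{-hw}\Ps'e^{-hw}$ on $L^2(\M,g')$, where $\Ps'=h^2\Delta_{g'}$.

Let $\mathcal T:L^2(\R^2)\to L^2(\R^4)$ be the FBI isometry with the standard Gaussian window. For a symbol $b$ compactly supported over the chart, let $\Op(b)$ be the anti-Wick operator $\mathcal T^*b\mathcal T$, cut off to the chart. Let $a$ be such a symbol, equal to $1$ near the unit covectors of $g'$ over $\Omega$ and supported in $\frac12<|\xi|_{g'}<2$. By ellipticity, $\Pi_\lambda v=\Pi_\lambda\Op(a)v+o(1)$.

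Fix $t_0>0$ much smaller than the injectivity radii. There is a Schwartz function $f\ge0$ with $f\ge1$ on $[-5,5]$ and $\supp\hat f\subset[-t_0,t_0]$. Since $\Pi_\lambda\le f((\Ps-1)/h)$,
\begin{equation}\label{eq:window}
\|\Pi_\lambda v\|^2\le C\int_{-t_0}^{t_0}\left|\left\langle e^{-it\Ps/h}\Op(a)v,\Op(a)v\right\rangle\right|dt+o(1).
\end{equation}
For $z=(x,\xi)\in\supp a$, let $\gamma_z$ be the geodesic of $g'$ given by the Hamiltonian flow of $|\xi|_{g'}^2$. Put
\[\phi_t(z)=2|\xi|_{g'}^2\int_0^tw(\gamma_z(s))\,ds=\sum_{k\text{ active}}\zeta_k\phi_{t,k}(z).\]
Each derivative of $w$ and of $ae^{i\phi_t}$ is $h^{-o(1)}$, and $\Ps-\Ps'$ has principal symbol $-2hw|\xi|_{g'}^2$. We use the symbol calculus and Egorov's theorem for bounded times \cite[Chapters 4, 11, and 13]{Zw}. They show that the two leading terms in the $t$-derivative of $e^{it\Ps/h}e^{-it\Ps'/h}\Op(ae^{i\phi_t})$ cancel, and that the remainder is $O(h^{\frac12})$. Hence,
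\[e^{-it\Ps/h}\Op(a)=e^{-it\Ps'/h}\Op\left(ae^{i\phi_t}\right)+O\left(h^{\frac12}\right).\]
So up to $o(1)$, the inner product in \eqref{eq:window} equals
\[X_t=\int e^{i\phi_t}\,d\mu_t,\quad\text{where }d\mu_t=a\,\mathcal Tv\,\ol{\mathcal Tv_t}\,dxd\xi.\]
Here, $v_t$ is bounded in $L^2$ and does not depend on $\zeta$. The marginal $\int|\mathcal Tv|^2\,d\xi$ is a Gaussian average of $|v|^2$, so it is at most $1$. By the Cauchy-Schwarz inequality, for any set $E$ in the chart,
\begin{equation}\label{eq:mu}
|\mu_t|\left(\{x\in E\}\right)\le C|E|^{\frac12}.
\end{equation}

\textit{Step 3}. Let $C_1r\le|t|\le t_0$ with $C_1$ large, and let $p=\lfloor\kappa^{-\frac{1}{16}}\rfloor$. We show that for large $\lambda$,
\begin{equation}\label{eq:moment}
\left(\E_\zeta|X_t|^{2p}\right)^{\frac{1}{2p}}\le C\kappa^{\frac{1}{16}}.
\end{equation}
Write $\operatorname{sinc}s=\sin s/s$. Expanding the power gives
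\[\E_\zeta|X_t|^{2p}\le\int\prod_{k\text{ active}}\left|\operatorname{sinc}\left(\sum_{i=1}^{2p}(-1)^i\phi_{t,k}(z_i)\right)\right|\,d|\mu_t|(z_1)\cdots d|\mu_t|(z_{2p}).\]
From now on, $\gamma_z$ denotes the segment between the times $0$ and $t$. Say that $z$ is \textit{close} to $z'$ if the base point of $z$ is within $\kappa^{\frac12}$ of the geodesic segment of length $20t_0$ centered at $z'$. If $z$ is not close to $z'$, then the set of points of $\gamma_z$ within $4\kappa$ of $\gamma_{z'}$ has diameter $O(\kappa^{\frac12})$. Indeed, two such points at distance $\tau$ force the two geodesics to stay within $O(\kappa/\tau)$ of each other.

Suppose first that some $z_i$ is not close to any other $z_l$. The components of $Z$ have diameter $O(r)$ and are separated by gaps comparable to $r$. So $\gamma_{z_i}$ contains an arc of length $cr$ at distance at least $cr$ from $Z$. Remove from this arc the points within $4\kappa$ of the other segments. Their total length is $O(p\kappa^{\frac12})=o(1)$. Each remaining point is within $\kappa$ of a center $x_{\nu,k}$, and this gives at least $cr/\kappa$ active indices $k$. For each of them,
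\[|\phi_{t,k}(z_i)|\ge c\Lambda\kappa\ge2\quad\text{and}\quad\phi_{t,k}(z_l)=0\text{ for }l\ne i.\]
So the integrand is at most $2^{-cr/\kappa}$.

Otherwise, there is a map $i\mapsto l(i)\ne i$ such that $z_i$ is close to $z_{l(i)}$ for every $i$. There are at most $(2p)^{2p}$ such maps, and each has at most $p$ cycles. Drop the condition at one index in each cycle, which leaves a forest, and integrate starting from its leaves. By \eqref{eq:mu}, each of the remaining conditions gives a factor $C\kappa^{\frac14}$, and there are at least $p$ of them. Therefore,
\[\E_\zeta|X_t|^{2p}\le C^p2^{-cr/\kappa}+\left(Cp^2\kappa^{\frac14}\right)^p,\]
which proves \eqref{eq:moment}.

The times $|t|\le C_1r$ contribute $O(r)$ to \eqref{eq:window}. By \eqref{eq:moment} and the inequalities of Minkowski and Markov, the other times contribute more than $r$ with probability at most $e^{-p}$. Since $p$ is comparable to $H^3$, the series $\sum_\lambda\exp(H^2-p)$ converges. A union bound over $\mathcal V_\lambda$ and the Borel-Cantelli lemma complete the proof.
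\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Fix $\chi_0\in C_0^\infty(12Q_0)$ equal to $1$ on $8Q_0$, and $\chi_1\in C_0^\infty(6Q_0)$ equal to $1$ on $3Q_0$. For a square $Q=x_Q+rQ_0$ of the grid in $\Omega$ and an integer $\lambda$, put
\[V_Q(x)=\chi_0(x)\left(U(x_Q+rx)-U(x_Q)\right)\quad\text{and}\quad\lambda_Q=\left\lfloor re^{U(x_Q)}\lambda\right\rfloor.\]
Then $V_Q=O(r)$ in $C^\infty(\T)$, and the list $\Lc(V_Q,\lambda_Q)$ depends only on $g_\omega|_{16Q}$. For each class of squares, let $\mathcal V_\lambda$ consist of the functions
\[ce^{-2U}\sum_Q\pm1_Q\,v_Q\left(\frac{\cdot-x_Q}{r}\right),\quad\text{where }v_Q\in\Lc(V_Q,\lambda_Q).\]
Here, $c>0$ is a constant that makes them bounded by $1$. For large $\lambda$, there are at most $\exp(H^2)$ of them. We fix $\omega$ such that the conclusion of Proposition \ref{prop:random} holds for every $\Omega$, every $r$, and every class. This excludes a null set.

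Let $\{u_j\}$ be a high-frequency sequence with local weak limit $F$. Take $\lambda=\lfloor\lambda_j\rfloor$, and put
\begin{gather*}
u_Q(x)=\chi_1(x)u_j(x_Q+rx),\quad M_Q=\|u_Q\|+\lambda_Q^{-1}\left\|(\Delta_{V_Q}-\lambda_Q^2)u_Q\right\|,\\
\epsilon_Q=\max_{v\in\Lc(V_Q,\lambda_Q)}\left|\int_{Q_0}u_Qv\,dx\right|.
\end{gather*}
Both $\nabla u_j$ and $(\Delta-\lambda^2)u_j$ are $O(\lambda)$ in $L^2(\M)$, and $\Pi_\lambda u_j=u_j$. So for fixed $r$ and large $j$,
\[r^2\sum_QM_Q^2\le C\quad\text{and}\quad r^2\sum_Q\epsilon_Q\le Cr^{\frac12},\]
with $C$ independent of $r$. We now let $r=r_j\to0$ so slowly that these bounds persist and $r_j\lambda_j\to\infty$.

Let $\mu_{j,Q}$ be the law in $C(\R^2)$ of $y\mapsto u_Q(x+y/\lambda_Q)$, where $x$ is uniform in $Q_0$. Along a subsequence, the average of $\mu_{j,Q}$ over $Q$ converges to a law $\mu_\Omega$. Since $r_j\to0$, $\mu_\Omega$ is also the limit of $u_j(\exp_x(y/\lambda_j))$ when $x$ has the Lebesgue distribution on $\Omega$ and the frame is the normalized coordinate frame.

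Choose $Q$ uniformly at random. The triples $(\mu_{j,Q},M_Q,\epsilon_Q)$ are tight, because the averages of the $\mu_{j,Q}$ are tight. Along a further subsequence, they converge in law to a triple $(\mu,M,0)$, and $\mu_\Omega$ is the average of $\mu$. Each point in the support of this limit is approached along a sequence of squares $Q_j$. That sequence satisfies the hypotheses of Theorem \ref{thm:inverse}. So $\mu$ is almost surely Gaussian modulo plane waves, and hence so is $\mu_\Omega$.

Finally, the law of $F$ is bounded by a constant times the rotation average of $\sum_\Omega\mu_\Omega$. By Section \ref{sec:waves}, $F$ is Gaussian modulo plane waves. \qed

\section{Equidistribution and the random wave conjecture}\label{sec:Berry}
In this section, we deduce the remaining results from Theorem \ref{thm:main}.

\subsection{Proofs of Theorem \ref{thm:equiv} and Corollary \ref{cor:nodal}}
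\begin{proof}[Proof of Theorem \ref{thm:equiv}]
(ii)$\Rightarrow$(i). Let $F$ be a local weak limit. By Fatou's lemma and the ergodic theorem, \eqref{eq:Planck} gives $\E_\iota F(0)F(y)=J_0(|y|)$ almost surely for each $y$. So almost every ergodic component has the spectral measure $\sigma$, which has no atoms. By Theorem \ref{thm:main}, almost every component is the Gaussian random wave.

(i)$\Rightarrow$(ii). The geodesic flow preserves the Liouville measure, so $\E F_j(z)^2=1=\E F(z)^2$ for all $z$. Hence, the integrals of $F_j^2$ over a fixed ball are uniformly integrable, and we can pass to the limit in $j$ in \eqref{eq:Planck}. The ergodicity of the Gaussian random wave then gives (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nodal}]
Suppose that $F^c\ne0$ in a set of ergodic components of positive measure, and consider such a component. Let $\mathcal B$ be the closed disk of radius $3$. The support of the law of $F^c$ in $C(\mathcal B)$ is the closed span of the real plane waves with frequencies in $\supp\rho_{F^c}^\iota$. This set of frequencies is infinite. By analyticity, a measure on $\mathcal B$ that annihilates these plane waves annihilates all plane waves with frequencies in $\Sb$. So the support contains $J_0(|y|)$ and almost every path of $F^p$.

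Since $F^c$ is independent of $F^p$, the support of the law of $F$ contains every multiple of $J_0(|y|)$. As $J_0(3)<0$, for every $T>0$, the open event
\[F(0)>T\quad\text{and}\quad F<0\text{ on }\partial\mathcal B\]
has positive probability. Its probability for $F_j$ is therefore bounded below for large $j$. This shows that $\|u_j\|_{L^\infty(\M)}\to\infty$. It also shows that a set of area bounded below is covered by nodal domains of diameter at most $6/\lambda_j$, each of which has area $O(\lambda_j^{-2})$.
\end{proof}

\subsection{The fourth moment}
Theorem \ref{thm:fourth} follows from Theorem \ref{thm:main} and the next proposition.

\begin{prop}\label{prop:fourth}
Let $g$ be any smooth metric on $\M$, and let $\{u_j\}$ be a high-frequency sequence that is equidistributed in the phase space. Then $\liminf\int_\M u_j^4\,dm\ge3$. If $\int_\M u_j^4\,dm\to3$, then almost every ergodic component of every local weak limit has the spectral measure $\sigma$.
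\end{prop}

\begin{proof}
We may assume that the fourth moments are bounded. They need not be uniformly integrable, so we work with limits of moments instead of limits in law. Let $\phi\ge0$ be a member of a smooth partition of unity subordinate to isothermal charts, and let $\tilde\chi$ be a cutoff to the chart that equals $1$ near $\supp\phi$. Choose $x$ with distribution proportional to $\phi\,dm$, and put
\[f_j(y)=(\tilde\chi u_j)\left(x+e^{-U(x)}y/\lambda_j\right)\quad\text{and}\quad f_\alpha=\alpha(D)f_j(0)\quad\text{for }\alpha\in C_0^\infty(\R^2).\]
Functions in $E_\lambda$ satisfy $\|u\|_{L^\infty}\le C\lambda^{\frac12}\|u\|_{L^2}$; see \cite{So}. We apply this to $u_j$ and $(\Delta-\lambda_j^2)u_j$. It follows that $f_\alpha$ is bounded in $L^4$, and that up to $o(1)$ in $L^4$, it depends only on $\alpha|_\Sb$ and equals $f_j(0)$ when $\alpha|_\Sb=1$. So we regard $\alpha$ as an element of $C^\infty(\Sb)$, and write $f$ for $f_\alpha$ with $\alpha=1$.

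Let $\Kc$ be the Hilbert space generated by $1$ and the products $f_\alpha f_\beta$, with the inner product $\lim_j\E[X\ol{X'}]$ along a fixed non-principal ultrafilter. Translations act unitarily and continuously on $\Kc$, by multiplying $\alpha$ and $\beta$ by $e^{iy\cdot\theta}$. The spectrum of $f_\alpha f_\beta$ lies in $\supp\alpha+\supp\beta$. Let $I(\alpha)$ be the projection of $f_\alpha f$ to the invariant vectors. Then the projection of $f_\alpha\ol{f_\beta}$ is $I(\alpha\ol\beta)$. If $\alpha>0$, then $I(\alpha)$ is a limit of averages of translates of $|f_{\sqrt\alpha}|^2$. Hence, there is a positive measure $\Gamma$ on $\Sb\times\Sb$ such that
\[\langle I(\alpha),I(\beta)\rangle_\Kc=\iint\alpha(\theta)\ol{\beta(\theta')}\,d\Gamma.\]

\textit{Step 1}. We show that
\begin{equation}\label{eq:Gamma}
\Gamma=\sigma\otimes\sigma+\Gamma_0,\quad\text{where }\Gamma_0\ge0\text{ is supported on }\{\theta'=\pm\theta\}.
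\end{equation}
As a function of $x$, $f_\alpha$ is the image of $\tilde\chi u_j$ under the semiclassical operator with symbol $\alpha(e^{-U(x)}\xi)$. So $(\nabla^2+\lambda_j^2e^{2U})f_\alpha=O(\lambda_j)$ in $L^2$ near $\supp\phi$. There, the current
\[J_\alpha=\lambda_j^{-1}\Imr\left(\ol{f_\alpha}\nabla_xf_\alpha\right)\]
is bounded in $L^2$. Its divergence is bounded in $L^{\frac43}$, and hence precompact in $H^{-1}$. By equidistribution, $J_\alpha$ converges weakly to $e^U\int\theta|\alpha|^2\,d\sigma$. By the div-curl lemma of Murat and Tartar \cite{T}, $J_\alpha\wedge J_\beta$ converges in distributions to the wedge product of the weak limits. Thus,
\[\lim_j\E\left[e^{-2U}J_\alpha\wedge J_\beta\right]=\iint|\alpha(\theta)|^2|\beta(\theta')|^2\,\theta\wedge\theta'\,d\sigma d\sigma.\]
On the other hand, $e^{-U}J_\alpha$ defines the element $\Rer(\ol{f_\alpha}f_{\theta\alpha})$ of $\Kc^2$. It is divergence free for the action of translations, and its invariant part is $I(\theta|\alpha|^2)$. At each non-zero frequency, two divergence free fields in the plane are parallel. So only the invariant parts contribute to the wedge product, and the same limit equals the integral above with $\Gamma$ in place of $\sigma\otimes\sigma$. Therefore, the two measures agree where $\theta\wedge\theta'\ne0$. This proves \eqref{eq:Gamma}.

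\textit{Step 2}. We compute the spectral measure of $f^2\in\Kc$ on $0<|\xi|<2$. Let $\alpha$ and $\beta$ be supported on short closed arcs $\mathcal A$ and $\mathcal A'$ with $\mathcal A\cap\pm\mathcal A'=\emptyset$. Then $\mathcal A-\mathcal A$ and $\mathcal A'-\mathcal A'$ meet only at $0$. Hence, only the invariant parts of the two factors contribute to
\[\lim_j\E\left[\left(f_\alpha(y)\ol{f_\alpha}\right)\left(f_\beta(y)\ol{f_\beta}\right)\right]=\iint e^{iy\cdot(\theta+\theta')}|\alpha(\theta)|^2|\beta(\theta')|^2\,d\Gamma.\]
By \eqref{eq:Gamma}, $f_\alpha f_\beta$ has the spectral measure $(|\alpha|^2\sigma)*(|\beta|^2\sigma)$.

Write a given frequency $\xi$ with $0<|\xi|<2$ as $\theta+\theta'$, and take $\alpha=1$ near $\theta$ and $\beta=1$ near $\theta'$. Then $f^2-2f_\alpha f_\beta$ has no spectrum near $\xi$. So on $0<|\xi|<2$, the spectral measure of $f^2$ is $2\sigma*\sigma$, which has mass $2$. Its mass at $0$ is $\|I(1)\|_\Kc^2=\Gamma(\Sb\times\Sb)$. Therefore,
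\[\lim_j\frac{\int_\M\phi u_j^4\,dm}{\int_\M\phi\,dm}=\|f^2\|_\Kc^2\ge3+\Gamma_0(\Sb\times\Sb).\]
Summing over the partition of unity proves the lower bound, as the ultrafilter is arbitrary.

\textit{Step 3}. Suppose that the fourth moment tends to $3$. Then $\Gamma_0=0$ for every $\phi$ and every ultrafilter. By equidistribution, $\langle I(\alpha),1\rangle_\Kc=\int\alpha\,d\sigma$, and by \eqref{eq:Gamma}, $\|I(\alpha)\|_\Kc=|\int\alpha\,d\sigma|$. So $I(\alpha)$ is the constant $\int\alpha\,d\sigma$. For $\alpha=e^{iy\cdot\theta}$, this reads
\[\lim_{K\to\infty}\lim_j\E\left|\frac{1}{\pi K^2}\int_{|z|\le K}f_j(z)f_j(z+y)\,dz-J_0(|y|)\right|^2=0.\]
By Fatou's lemma and the ergodic theorem, almost every ergodic component of every limit in law of $f_j$ has the spectral measure $\sigma$. Every local weak limit is a mixture of rotations of such limits, which completes the proof.
\end{proof}

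\end{document}
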